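\documentclass[10pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[T1]{fontenc}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\so}{\mathscr{O}}
\newcommand{\sv}{\mathscr{V}}
\newcommand{\se}{\mathscr{E}}
\newcommand{\sff}{\mathscr{F}}
\newcommand{\sg}{\mathscr{G}}
\newcommand{\sll}{\mathscr{L}}
\newcommand{\sq}{\mathscr{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\gm}{\mathfrak{m}}
\newcommand{\bF}{\breve{F}}
\newcommand{\bO}{\breve{O}}
\newcommand{\rg}{\mathrm{R}\Gamma}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\LC}{LC}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
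\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}
\title{Rational coherent cohomology of Lubin--Tate spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to torsion of bounded exponent, the continuous cohomology of the group $\SL_1(O_D)$ with coefficients in every automorphic vector bundle on Lubin--Tate space, at any height and over any finite extension of $\Q_p$. Only the bundles of differential forms contribute, and we give closed formulas for their Betti numbers. Over $\Q_p$ this yields the rational homotopy groups of the infinite cyclotomic extension of the $K(n)$-local sphere, which finishes a computation left open in \cite{Li}. The proof uses the integral Hodge--Tate comparison theorem, the duality of the Lubin--Tate and Drinfeld towers, and $p$-torsion \'etale cohomology with compact support.
\end{abstract}

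\maketitle
\setcounter{tocdepth}{2}
{\small\tableofcontents}

\section{Introduction}

Fix a finite extension $F$ of $\Q_p$, of degree $f$ and with ring of integers $O$, and an integer $n=d+1\geq 2$. Let $\bF$ be the completed maximal unramified extension of $F$ and $\bO$ its ring of integers. The one-dimensional formal $O$-module of height $n$ over $\ov{\mathbf F}_p$ has a universal deformation $\mathbf H$ over the Lubin--Tate ring
$$A\simeq \bO[[u_1,\ldots,u_d]].$$
This ring carries an action of $O_D^\times$, where $D$ is the central division algebra of invariant $1/n$ over $F$. We write $G=\SL_1(O_D)$ for the kernel of the reduced norm.

Hopkins and Gross \cite{HG} studied the equivariant vector bundles that come from the Hodge filtration
$$0\to \sq\to \mathscr M\to \sll\to 0 .$$
Here $\sll=\Lie \mathbf H$, and $\mathscr M$ is the Lie algebra of the universal additive extension of the $O$-module $\mathbf H$, which is free of rank $n$. A \emph{weight} is a tuple $\kappa=(a;\lambda)\in\Z\times\Z^d$ with $\lambda_1\geq\cdots\geq\lambda_d$. It defines the \emph{automorphic bundle}
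$$\sv_\kappa=\sll^{\otimes a}\otimes S_\lambda(\sq),$$
where $S_\lambda$ is an integral form of the irreducible representation of $\GL_d$ of highest weight $\lambda$. By \cite[\S17, \S22]{HG}, $\det\mathscr M$ is trivial as a $G$-bundle, and the module $\Omega^1$ of continuous differentials of $A/\bO$ is $\sll^{-1}\otimes\sq$. So $\sv_\kappa$ depends only on $\kappa$ modulo $\Z\cdot(1;1,\ldots,1)$, and $\Omega^j$ has weight $\kappa_j=(-j;1^j,0^{d-j})$. We call $\kappa$ \emph{exceptional} if it is congruent to one of $\kappa_0,\ldots,\kappa_d$.

For $F=\Q_p$, the continuous cohomology of these modules is the algebraic input of $K(n)$-local homotopy theory. Barthel, Schlank, Stapleton and Weinstein \cite{BSSW} computed the rational cohomology of the Morava stabilizer group with coefficients in $A$. Li \cite{Li} treated the group $G$ and the line bundles $\sll^{-t}$, for odd $p$ and all $t\neq n$. The remaining line bundle is $\sll^{-n}=\Omega^d$. Li expressed its cohomology in terms of a line bundle on the formal model of Drinfeld's symmetric space, but that expression was not evaluated.

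The aim of this paper is to compute $H^i(G,\sv_\kappa)[1/p]$ for all $p$, $F$, $n$ and $\kappa$. Set
$$e_m(s)=\prod_{i=1}^m(1+s^{2i-1})^f,\qquad b_m(s)=e_m(s)-s^{f(2m-1)}e_{m-1}(s).$$

\begin{theorem}\label{main}
For every weight $\kappa$ and every $i\geq0$, the $\bO$-module $H^i(G,\sv_\kappa)$ is the direct sum of a finite free module and a module killed by a power of $p$.
\begin{enumerate}
\item If $\kappa$ is not exceptional, its rank is $0$.
\item For $0\leq j\leq d$, the polynomial $Q_j(s)=\sum_i\operatorname{rank}H^i(G,\Omega^j)\,s^i$ is given by
$$Q_j(s)=\frac1{(1+s)^f}\sum_{\substack{n_0+\cdots+n_r=n\\ n_0\geq n-j}}
s^{\,j-r+f(n^2-n_0^2-\cdots-n_r^2)}\;b'_{n_0}b_{n_1}\cdots b_{n_r}.$$
The sum is over all $r\geq0$ and all sequences of positive integers, and $b'_m=b_m$ except that $b'_{n-j}=e_{n-j}$.
\end{enumerate}
\end{theorem}

If $F=\Q_p$, then $Q_0=\prod_{i=2}^n(1+s^{2i-1})$ and $Q_j(1)=2^{n-j}3^{j-1}$ for $j\geq1$. In this case $Q_d=s+s^2$ for $n=2$, and $Q_d=s^2+3s^5+2s^6$ for $n=3$. For $n=2$ and $p\geq5$, the value of $Q_1$ can also be obtained, by duality, from the computations of Shimomura--Yabe as revised by Behrens \cite{Beh}.

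Let $E_n$ be Morava $E$-theory over $\ov{\mathbf F}_p$, with its action of $\mathbb G_n=O_D^\times\rtimes\widehat\Z$. Let $S\mathbb G_n$ be a closed subgroup of $\mathbb G_n$ that meets $O_D^\times$ in $G$ and surjects onto $\widehat\Z$. The main example is the kernel of the determinant, for which $E_n^{hS\mathbb G_n}$ is the infinite cyclotomic extension of the $K(n)$-local sphere \cite{Wes}, \cite[Def. 2.6]{Li}.

\begin{theorem}\label{cyclo}
Let $F=\Q_p$, with $p$ arbitrary. Then
$$\sum_{k\in\Z}\dim_{\Q_p}\big(\pi_kE_n^{hS\mathbb G_n}\otimes\Q\big)\,s^k=\prod_{i=2}^n(1+s^{1-2i})+s^{2n}Q_d(s^{-1}).$$
In particular, the total dimension is $2^{n-1}+2\cdot3^{n-2}$.
\end{theorem}

For odd $p$, the first term is due to Li. The second one is the Poincar\'e polynomial of the square-zero ideal left undetermined in \cite[Th. 1.1]{Li}. Both theorems are rational statements: we do not determine the exponent of the torsion.

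\medskip
\noindent{\em Local cohomology and cohomology with compact support.}
The method of \cite{BSSW} has two steps. Integral $p$-adic Hodge theory and Tate's results on Galois cohomology convert coherent cohomology into pro-\'etale cohomology of the generic fibre. The latter is then moved, by the duality of the two towers, to Drinfeld's symmetric space $\HH\subset\PP^d$, on which $G'=\SL_n(O)$ acts linearly. For constant coefficients one concludes using the acyclicity of the semistable model of $\HH$. For general $\kappa$ this is not available. As in \cite{Li}, the lattice that one obtains on $\HH$ comes from $\PP^d_O$, and it is not stable under $\SL_n(F)$.

We take advantage of the fact that this lattice extends to $\PP^d$. Its cohomology \emph{with compact support} on $\HH$ can be computed from $\PP^d$ and its rational linear subspaces, with no formal model of $\HH$ at all. On the Lubin--Tate side, cohomology with compact support gives the local cohomology $H^n_\gm$ at the maximal ideal $\gm$ of $A$. This leads to the following statement, in which $\Sp_j$ is a generalized Steinberg representation (see Section \ref{steinberg}).

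\begin{theorem}\label{local}
Let $i\geq0$.
\begin{enumerate}
\item If $\kappa$ is not exceptional, $H^i(G,H^n_\gm(\sv_\kappa))$ is killed by a power of $p$.
\item For $0\leq w\leq d$, the module $H^i(G,H^n_\gm(\Omega^w))$ has finite corank over $\bO$, equal to the $\Z_p$-corank of $H^i(G',\Sp_{d-w}\otimes\Q_p/\Z_p)$.
\end{enumerate}
\end{theorem}

Theorem \ref{main} follows by combining local duality for $A$ with Poincar\'e duality for $G$, as in Gross--Hopkins duality \cite{Str}, once the coranks in (2) are known. We identify these with the dimensions of $\Tor$ groups over the ring $\bigoplus_mH_*(\mathfrak{gl}_m^{\oplus f})$, and compute them in Section \ref{combinatorics}.

\medskip
\noindent{\em Proof of Theorem \ref{local}.}
We work with the torsion \'etale sheaf $\so/\so^+$, so that all modules are discrete. In Section \ref{LT} we use the Hodge--Tate comparison theorem of Bhatt--Morrow--Scholze to compute its cohomology with compact support on Lubin--Tate space. In Section \ref{Dr} we apply the resolution of Schneider--Stuhler \cite{SS} and Orlik \cite{Orl} on $\HH$. That resolution was used with $p$-torsion coefficients in \cite{CDHN}; for coefficients in $\so^+/p$ on period domains, see \cite{PY}. Each of its terms is induced from a parabolic subgroup. Galois cohomology selects a single Hodge--Tate component of such a term. By the Borel--Weil--Bott theorem, this component has no rational group cohomology unless $\kappa$ is exceptional.

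\medskip
\noindent{\em Notation and conventions.}
We denote by $\varpi$ a uniformizer of $F$ and by $C$ the completion of an algebraic closure of $\bF$. The cyclotomic character is $\chi$, and $\chi_F$ is the Lubin--Tate character, with values in $O^\times\subset C^\times$. Both have Sen weight $1$. Twists by a character $\theta$ are written $M(\theta)$, and $M(k)=M(\chi^k)$. We put $|\kappa|=a+\lambda_1+\cdots+\lambda_d$.

We fix a finite extension $L/\bF$, with absolute Galois group $\sg$, so large that $\chi_F|_\sg=\eta^n$ for a continuous character $\eta:\sg\to O^\times$. Cohomology of profinite groups is continuous cohomology, and finite $A$-modules have the $\gm$-adic topology. The rigid generic fibre of $\operatorname{Spf}A$ is $X$. If $\se$ is a vector bundle on a formal scheme, $\ov\se$ denotes the \'etale sheaf $\se\otimes(\so/\so^+)$ on the generic fibre; in particular $\ov\so=\so/\so^+$.

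\section{Preliminaries}

\subsection{Isogenies and Galois cohomology}

An object of an abelian category is \emph{negligible} if it is killed by a power of $p$. An \emph{isogeny} is a map with negligible kernel and cokernel. It has an inverse up to a power of $p$, so being isogenous is an equivalence relation, written $\sim$. A torsion $\bO$-module has \emph{corank} $r$ if it is isogenous to $(\bF/\bO)^r$. Submodules of $(\bF/\bO)^r$ are artinian, so a submodule of a module of finite corank has finite corank.

\begin{lemma}\label{tate}
Let $\Gamma$ be a profinite group and $M$ a bounded complex of discrete torsion $O_L[\Gamma]$-modules. Let $\theta:\sg\to O^\times$ be a continuous character.
\begin{enumerate}
\item If $\theta$ has nonzero Sen weight, $H^i(\Gamma\times\sg,M\otimes_{O_L}O_C(\theta))$ is negligible for all $i$.
\item We have $H^i(\Gamma\times\sg,M\otimes_{O_L}O_C)\sim H^i(\Gamma,M)\oplus H^{i-1}(\Gamma,M)$.
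\end{enumerate}
\end{lemma}

\begin{proof}
By Tate and Sen \cite{Tat}, \cite{Sen}, $H^*(\sg,C(\theta))=0$ in case (1), while $H^*(\sg,C)$ has the $L$-basis $1,\log\chi$. Consider the complex of continuous cochains $C^\bullet(\sg,O_C(\theta))$ in case (1), and the cone of
$$(1,\log\chi):O_L\oplus O_L[-1]\to C^\bullet(\sg,O_C)$$
in case (2). Each is the complex of unit balls of an exact complex of Banach spaces. By the open mapping theorem it has negligible cohomology in each degree. This remains true after tensoring with $M$, because the terms are flat over the discrete valuation ring $O_L$. Finally $M\otimes C^\bullet(\sg,O_C(\theta))=C^\bullet(\sg,M\otimes O_C(\theta))$, and it remains to take $\Gamma$-cohomology.
\end{proof}

\subsection{The Hodge--Tate comparison}

Let $\mathfrak Y$ be a smooth $p$-adic formal scheme of finite type over $O_C$, of relative dimension at most $d$, with generic fibre $Y$. Let $\nu:Y_{\text{pro\'et}}\to\mathfrak Y_{\rm Zar}$ be the projection. Put $\widetilde\Omega_{\mathfrak Y}=\mathrm L\eta_{\zeta_p-1}\mathrm R\nu_*\widehat\so^+$, where $\mathrm L\eta$ is the d\'ecalage functor.

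\begin{theorem}{\rm(Bhatt--Morrow--Scholze, \cite[Th. 8.3]{BMS})}\label{bms}
There are natural $\so_{\mathfrak Y}$-linear isomorphisms $H^j(\widetilde\Omega_{\mathfrak Y})\simeq\Omega^j_{\mathfrak Y}\{-j\}$, where $O_C\{1\}=(\zeta_p-1)^{-1}O_C(1)$.
\end{theorem}

By \cite[Lemma 6.4]{BMS}, $H^j(\widetilde\Omega_{\mathfrak Y})$ is the quotient of $\mathrm R^j\nu_*\widehat\so^+$ by its $(\zeta_p-1)$-torsion, and the canonical map $\widetilde\Omega_{\mathfrak Y}\to\mathrm R\nu_*\widehat\so^+$ induces multiplication by $(\zeta_p-1)^j$ on it. So the cohomology sheaves of the cone of this map are killed by a power of $p$ that depends only on $d$. We will use two consequences.

\begin{enumerate}
\item[(HT1)] If $\mathfrak Y$ is affine, there is a natural $\so(\mathfrak Y)$-linear isogeny between $H^j(Y_{\text{pro\'et}},\widehat\so^+)$ and $\Omega^j(\mathfrak Y)(-j)$. Its kernel and cokernel are killed by a power of $p$ that depends only on $d$.
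\item[(HT2)] Let $\operatorname{sp}:Y_{\text{\'et}}\to\mathfrak Y_{\rm Zar}$ be the specialization map. For a vector bundle $\se$ on $\mathfrak Y$, there is a natural isogeny
$$\mathrm R^j\operatorname{sp}_*\ov\se\sim\se\otimes\Omega^j_{\mathfrak Y}\otimes_{O_C}(C/O_C)(-j).$$
\end{enumerate}
For (HT2), tensor the canonical map with $\se\otimes\Q_p/\Z_p$. Naturality includes automorphisms that are semilinear over $C$.

\subsection{Equivariant cohomology with compact support}\label{compact}

Let $Y$ be a partially proper rigid space over $C$, or a pro-\'etale torsor over such a space under a profinite group. For a torsion \'etale sheaf $\sff$ we have
$$\rg_c(Y,\sff)=\varinjlim_Z\rg_Z(Y,\sff),$$
where $Z$ runs through the closed quasi-compact subsets \cite[Ch. 5]{Hub}. Those with retrocompact complement are cofinal. For them, $\rg_Z$ is the fibre of a restriction map between two quasi-compact quasi-separated opens. Hence $\rg_c$ commutes with filtered colimits of sheaves, and it turns inverse limits of finite \'etale covers into colimits \cite[\S14]{Sch2}.

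Suppose that a profinite group $\Gamma$ acts continuously on $(Y,\sff)$. We write $H^*_{c,\Gamma}(Y,\sff)$ for the cohomology of the totalization of $\rg_c(Y\times\Gamma^\bullet,\sff)$, and we drop the index $c$ if $Y$ is quasi-compact. The groups $H^b_c(Y,\sff)$ are discrete $\Gamma$-modules, and there is a spectral sequence
\begin{equation}\label{HS}
E_2^{a,b}=H^a(\Gamma,H^b_c(Y,\sff))\Rightarrow H^{a+b}_{c,\Gamma}(Y,\sff).
\end{equation}
If $Y'\to Y$ is a $\Gamma$-equivariant torsor under a profinite group $\Gamma'$, pro-\'etale descent gives
\begin{equation}\label{descent}
H^*_{c,\Gamma}(Y,\sff)\simeq H^*_{c,\Gamma\times\Gamma'}(Y',\sff).
\end{equation}

\subsection{The two towers}

Let $\PP=\PP^d_O$ be the space of lines in $O^n$, with tautological sequence $0\to\sll'\to\so^n\to\sq'\to0$. Put
$$\sv'_\kappa=\sll'^{\otimes a}\otimes S_\lambda(\sq').$$
Drinfeld's space $\HH$ is the open subspace of the generic fibre of $\PP$ formed by the lines that lie in no $F$-rational hyperplane. Let $T$ be the Tate module of $\mathbf H$, a local system of free $O$-modules of rank $n$ on $X$. Let $X_\infty\to X$ be the $\GL_n(O)$-torsor of its bases.

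\begin{theorem}{\rm(Faltings, Fargues, Scholze--Weinstein, \cite{Fal}, \cite{FGL}, \cite[\S6.4, \S7.2]{SW}, \cite[\S2]{Wei})}\label{towers}
\begin{enumerate}
\item There is a $G$-equivariant isomorphism $\bigwedge^n_OT\simeq O(\chi_F)$ on $X$.
\item There is an $O_D^\times$-equivariant exact sequence on $X_{\text{\rm pro\'et}}$
$$0\to\sll\otimes\widehat\so(1)\to T\otimes_O\widehat\so\to\sq\otimes\widehat\so\to0 .$$
The lattices induced by $T\otimes_O\widehat\so^+$ on the outer terms agree with $\sll\otimes\widehat\so^+(1)$ and $\sq\otimes\widehat\so^+$ up to a fixed power of $p$.
\item The line in {\rm(2)} defines a $\GL_n(O)$-equivariant map $X_\infty\to\HH_{\bF}$, which is a pro-\'etale torsor under $O_D^\times$.
\end{enumerate}
\end{theorem}

\begin{remark}
The bound in (2) comes from the integral Hodge--Tate complex of the $p$-divisible group underlying $\mathbf H$, whose cohomology is killed by a fixed power of $p$ (Faltings; see Fargues' part of \cite{FGL}, Ch. II). One takes the component on which $O$ acts through $O\subset\bO$. The corresponding idempotent has bounded denominator.
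\end{remark}

Set
$$\theta_\kappa=\eta^{|\kappa|}\chi^{-a}.$$
This character has Sen weight $|\kappa|/n-a$. For line bundles and $F=\Q_p$, the comparison of lattices in the next proof, together with this fractional weight, is due to Li \cite[\S5]{Li}.

\begin{proposition}\label{transfer}
For all $\kappa$, all $k\in\Z$ and all $i$, there is an isogeny of $O_L$-modules
$$H^i_{c,G\times\sg}\big(X_C,\ov{\sv_\kappa}(k)\big)\sim H^i_{c,G'\times\sg}\big(\HH_C,\ov{\sv'_\kappa}(\theta_\kappa\chi^k)\big).$$
\end{proposition}

\begin{proof}
By Theorem \ref{towers}(1), the local system $T(\eta^{-1})$ on $X_L$ has trivial determinant, $G$-equivariantly. Let $X^1\to X_L$ be the $G'$-torsor of its bases of determinant $1$. The group $G\times G'\times\sg$ acts on $X^1_C$.

The space $X^1_C$ is a fibre of the determinant map on $X_{\infty,C}$, and $O_D^\times$ permutes these fibres through the reduced norm. So, by Theorem \ref{towers}(3), the map $X^1_C\to\HH_C$ is a $G$-torsor. It is $G'\times\sg$-equivariant, because scaling a basis does not change the line.

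On $X^1$ we have $T=O^n(\eta)$. Theorem \ref{towers}(2) thus gives equivariant isomorphisms
$$\sll\otimes\widehat\so\simeq\sll'\otimes\widehat\so(\eta\chi^{-1}),\qquad \sq\otimes\widehat\so\simeq\sq'\otimes\widehat\so(\eta),$$
which respect the lattices up to a fixed power of $p$. The same then holds for the induced isomorphism $\sv_\kappa\otimes\widehat\so\simeq\sv'_\kappa\otimes\widehat\so(\theta_\kappa)$. Hence the pullbacks of $\ov{\sv_\kappa}$ and $\ov{\sv'_\kappa}(\theta_\kappa)$ to $X^1_C$ are equivariantly isogenous. Now apply \eqref{descent} to both torsors.
\end{proof}

\section{Cohomology with compact support of Lubin--Tate space}\label{LT}

\subsection{Cohomology without support}

Put $A_C=O_C[[u_1,\ldots,u_d]]$.

\begin{lemma}\label{ball}
There is an $A$-linear $G\times\sg$-equivariant isogeny
$$H^j(X_{C,\text{\rm pro\'et}},\widehat\so^+)\sim\Omega^j\otimes_AA_C(-j).$$
\end{lemma}

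\begin{proof}
For $m\geq1$, let $B_m\subset X_C$ be the closed polydisc of radius $|\varpi|^{1/m}$. It is stable under $G\times\sg$, and so is its smooth model $\mathfrak B_m=\operatorname{Spf}\so^+(B_m)$. The inclusion $\Omega^j\otimes_A\so^+(B_m)\subset\Omega^j(\mathfrak B_m)$ has cokernel killed by $\varpi^j$. By (HT1), the tower $(H^j(B_m,\widehat\so^+))_m$ is therefore isogenous, as a tower, to $(\Omega^j\otimes_A\so^+(B_m)(-j))_m$. We have $\varprojlim\so^+(B_m)=A_C$. By the Milnor sequence, it suffices to show that $\varpi$ kills $\varprojlim^1\so^+(B_m)$.

Let $N_m\subset\so^+(B_m)$ be the module of series $\sum c_ku^k$ such that $|c_k|\leq1$ whenever the total degree $|k|$ is at most $m$. Then $N_{m+1}\subset N_m$ and $\varpi\so^+(B_m)\subset N_m$. Let $m'\geq2m$, and take an element of $N_{m'}$. Its coefficients in degrees $|k|\leq2m$ lie in $O_C$. For $|k|>2m$ we have
$$|c_k|\,|\varpi|^{|k|/m}\leq|\varpi|^{|k|/2m}\leq|\varpi| .$$
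So the image of $N_{m'}$ in $N_m/\varpi$ is the image of the polynomials of degree at most $2m$ over $O_C$, and it does not depend on $m'$. It follows that
$$({\varprojlim}^1N_m)/\varpi={\varprojlim}^1(N_m/\varpi)=0.$$
The module $\varprojlim^1N_m$ is derived $\varpi$-complete, being the cokernel of an endomorphism of $\prod N_m$. It vanishes by the derived Nakayama lemma.
\end{proof}

\subsection{Passage to local cohomology}

\begin{proposition}\label{LTc}
Let $\sv$ be an automorphic bundle. The group $H^b_c(X_C,\ov\sv)$ is negligible for $b\notin[d,2d]$. For $0\leq j\leq d$ there is an isogeny of discrete $O_L[G\times\sg]$-modules
$$H^{d+j}_c(X_C,\ov\sv)\sim H^n_\gm(\sv\otimes\Omega^j)\otimes_{\bO}O_C(-j).$$
\end{proposition}

\begin{proof}
Put $\sff_k=\sv\otimes\so^+/p^k$. For $\rho<1$ in $|C^\times|$, let $Z_\rho$ be the closed subset of $X_C$ defined by $|u_i|<\rho$ for all $i$. We have an exact triangle of complexes of $A_C$-modules
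$$\rg_c(X_C,\sff_k)\to\rg(X_C,\sff_k)\to\varinjlim_{\rho\to1}\rg(X_C\setminus Z_\rho,\sff_k).$$
Apply to it the functor $\rg_{(u)}$, the colimit over $N$ of the Koszul complexes on $u_1^N,\ldots,u_d^N$.

The first term is unchanged, because the $u_i$ are nilpotent in $\so^+/p^k$ on every quasi-compact open of $X_C$. On $X_C\setminus Z_\rho$, the ideal $(u_1^N,\ldots,u_d^N)\so^+$ contains all constants of absolute value at most $\rho^N$. These constants kill the $d+1$ cohomology sheaves of the Koszul complex of $\sff_k$. Let $\rho$ tend to $1$, with $N$ fixed. We find that the Koszul cohomology of the third term is killed by the maximal ideal of $O_C$, and in particular by $p$.

Now pass to the colimit over $N$, and then over $k$. We obtain a map
$$\rg_c(X_C,\ov\sv)\to\rg_\gm\big(\sv\otimes_A\rg(X_{C,\text{pro\'et}},\widehat\so^+)\big)[1]$$
whose cone has cohomology killed by $p$. It does not depend on the coordinates, since $\rg_{(u)}=\rg_\gm$ on $p$-power torsion complexes. So it is equivariant on cohomology.

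The sequence $\varpi,u_1,\ldots,u_d$ is regular on $A_C$, and $A_C/\gm^NA_C=(A/\gm^N)\otimes_{\bO}O_C$. Hence $\rg_\gm(\se\otimes_AA_C)=H^n_\gm(\se)\otimes_{\bO}O_C[-n]$ for every finite free $A$-module $\se$. The proposition follows from Lemma \ref{ball} and the hypercohomology spectral sequence of $\rg_\gm$.
\end{proof}

Twist by $\chi^w$, where $0\leq w\leq d$. By Lemma \ref{tate}, all rows of \eqref{HS} are negligible except the row $b=d+w$. Writing $M=H^n_\gm(\sv\otimes\Omega^w)$, we get
\begin{equation}\label{LTfinal}
H^{i+d+w}_{c,G\times\sg}\big(X_C,\ov\sv(w)\big)\sim\big(H^i(G,M)\oplus H^{i-1}(G,M)\big)\otimes_{\bO}O_L .
\end{equation}

\section{Cohomology with compact support of Drinfeld's space}\label{Dr}

\subsection{Generalized Steinberg representations}\label{steinberg}

For $I=\{i_1<\cdots<i_r\}\subset\{1,\ldots,d\}$, let $\mathrm{Fl}_I$ be the profinite set of flags $W_1\subset\cdots\subset W_r$ in $F^n$ with $\dim W_k=i_k$. Let $P_I\subset\GL_n$ be the stabilizer of the standard flag, and put $G'_I=G'\cap P_I(O)$. Thus $\mathrm{Fl}_I=G'/G'_I$. Let $W_I$ be the smallest member of the standard flag, with the convention $W_\varnothing=F^n$.

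For $0\leq j\leq d$, let $\mathscr S_j^\bullet$ be the complex of locally constant functions
$$\mathscr S_j^r=\bigoplus_{I\subset\{n-j,\ldots,d\},\ |I|=r}\LC(\mathrm{Fl}_I,\Z),\qquad0\leq r\leq j.$$
Its differential is the alternating sum of the pullback maps. By \cite[\S6]{SS}, it is exact except in degree $j$. Its cohomology in that degree is, by definition, the generalized Steinberg representation $\Sp_j$, a free abelian group.

\subsection{The resolution}

Let $Z_I$ be the projective bundle over $\mathrm{Fl}_I$ whose fibre at a flag is $\PP(W_1)_C$, and let $Z_\varnothing=\PP_C$. Thus
$$Z_I=G'\times^{G'_I}\PP(W_I)_C,$$
a closed subdiamond of $\PP_C\times\mathrm{Fl}_I$. Write $q_I:Z_I\to\PP_C$ for the projection and $\iota:\HH_C\to\PP_C$ for the inclusion.

\begin{lemma}\label{resolution}
For every torsion \'etale sheaf $\sff$ on $\PP_C$, the higher direct images of $q_I^*\sff$ under $q_I$ vanish, and the sequence
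$$0\to\iota_!\iota^*\sff\to\sff\to\bigoplus_{|I|=1}q_{I*}q_I^*\sff\to\cdots\to\bigoplus_{|I|=d}q_{I*}q_I^*\sff\to0$$
is exact.
\end{lemma}

\begin{proof}
The argument is that of \cite{SS} and \cite{Orl}. Let $x$ be a geometric point, and let $W_x$ be the smallest rational subspace that contains the line $x$. The fibre of $q_I$ at $x$ is the profinite set of flags whose members all contain $W_x$. The stalk of $\mathrm Rq_{I*}q_I^*\sff$ is the module of locally constant $\sff_x$-valued functions on this set, placed in degree $0$.

If $x\in\HH_C$, then $W_x=F^n$, and these sets are empty for $I\neq\varnothing$. Otherwise $W_x\neq F^n$, and the complex of stalks has the contracting homotopy
$$(h\phi)(W_1,\ldots,W_r)=\phi(W_x,W_1,\ldots,W_r),$$
where the right side is read as $0$ if $W_1=W_x$.
\end{proof}

We have $\rg_c(\HH_C,\sff)=\rg(\PP_C,\iota_!\iota^*\sff)$. So there is a spectral sequence
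\begin{equation}\label{ss1}
E_1^{r,b}=\bigoplus_{|I|=r}H^b(Z_I,\sff)\Rightarrow H_c^{r+b}(\HH_C,\sff).
\end{equation}
If $\sff$ is $G'\times\sg$-equivariant, there is also a spectral sequence
\begin{equation}\label{ss2}
E_1^{r,b}=\bigoplus_{|I|=r}H^b_{G'_I\times\sg}(\PP(W_I)_C,\sff)\Rightarrow H^{r+b}_{c,G'\times\sg}(\HH_C,\sff).
\end{equation}
The stalk of $\so/\so^+$ at a geometric point depends only on its valued residue field. Therefore the restriction of $\ov\se$ to a linear subspace is the sheaf attached to the restriction of the vector bundle $\se$.

\subsection{Constant coefficients}

\begin{proposition}\label{constant}
Let $0\leq w\leq d$ and $M'=\Sp_{d-w}\otimes\Q_p/\Z_p$. Then
$$H^{i+d+w}_{c,G'\times\sg}(\HH_C,\ov\so(w))\sim\big(H^i(G',M')\oplus H^{i-1}(G',M')\big)\otimes_{\Z_p}O_L.$$
\end{proposition}

\begin{proof}
Take $\sff=\Q_p/\Z_p$ in \eqref{ss1}. The odd rows vanish. The $k$-th power of the hyperplane class generates $H^{2k}$ of $\PP(W_I)_C$, and it is nonzero exactly when $I\subset\{k+1,\ldots,d\}$. So, for $0\leq k\leq d$, the row $b=2k$ is $\mathscr S^\bullet_{d-k}\otimes\Q_p/\Z_p(-k)$. The $E_2$-page is supported at the points $(d-k,2k)$, and no differential joins two of these. Hence
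$$H^{d+k}_c(\HH_C,\Q_p/\Z_p)\simeq\Sp_{d-k}\otimes\Q_p/\Z_p(-k),\qquad0\leq k\leq d,$$
and the other groups vanish (compare \cite{CDHN}).

By Scholze's primitive comparison theorem \cite[Th. 5.1]{Sch1}, the map
$$H^b(Y,\Q_p/\Z_p)\otimes O_C\to H^b(Y,\ov\so)$$
is an almost isomorphism when $Y$ is proper and smooth over $C$. Apply this to the spaces $\PP(W_I)_C$. By \eqref{ss1}, the map is then an isogeny for $Y=\HH_C$. We conclude by \eqref{HS} and Lemma \ref{tate}.
\end{proof}

\subsection{Non-exceptional weights}

We begin with a statement about algebraic groups over $F$.

\begin{lemma}\label{bott}
Let $0\leq w\leq d$, and let $\kappa=(-w;\lambda)$ be a weight different from $\kappa_w$. Fix $I$, put $W=W_I$, and let $\se=\Omega^w_{\PP(W)}\otimes\sv'_\kappa$. Then the algebraic group cohomology of $P_I$ with coefficients in the complex $\rg(\PP(W)_F,\se)$ vanishes.
\end{lemma}

\begin{proof}
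We may assume $w\leq\dim W-1$, since otherwise $\se=0$. Write $V=F^n$ and choose a line $x\subset W$. The group $P_I$ acts transitively on $\PP(W)$. The stabilizer of $x$ is
$$P'=U\rtimes(\GL(x)\times P''),\qquad U=\Hom(V/x,x),$$
where $P''\subset\GL(V/x)$ stabilizes the image of the standard flag. By Shapiro's lemma, we must show that $H^*(P',\se_x)=0$, where
$$\se_x=\textstyle\bigwedge^w\big((W/x)^\vee\otimes x\big)\otimes x^{\otimes-w}\otimes S_\lambda(V/x)=\bigwedge^w(W/x)^\vee\otimes S_\lambda(V/x).$$
Both $U$ and $\GL(x)$ act trivially on $\se_x$. So $\GL(x)$ acts on $H^b(U,\se_x)=\bigwedge^bU^\vee\otimes\se_x$ with weight $-b$. It follows that $H^*(P',\se_x)=H^*(P'',\se_x)$.

By the Borel--Weil--Bott theorem, the derived induction of $\bigwedge^w(W/x)^\vee$ from $P''$ to $\GL(V/x)$ is $\bigwedge^w(V/x)^\vee$, placed in degree $0$. Hence
$$H^*(P'',\se_x)=\Hom_{\GL(V/x)}\big(\textstyle\bigwedge^w(V/x),S_\lambda(V/x)\big).$$
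This is zero, because $\lambda\neq(1^w,0^{d-w})$.
\end{proof}

To pass to compact groups, we use Lazard's theorem \cite[V.2.3.10, V.2.4.10]{Laz} at the level of cochains \cite{Tam}. Let $\Gamma$ be a compact $p$-adic Lie group and $N$ a finite-dimensional continuous representation over $\Q_p$. There are natural maps
\begin{equation}\label{lazard}
C^\bullet_{\rm cont}(\Gamma,N)\leftarrow C^\bullet_{\rm la}(\Gamma,N)\to C^\bullet(\Lie\Gamma,N),
\end{equation}
where the middle term consists of the locally analytic cochains. The first map is a quasi-isomorphism. The second identifies $H^*(\Gamma,N)$ with $H^*(\Lie\Gamma,N)^\Gamma$.

\begin{proposition}\label{vanishing}
If $\kappa$ is not exceptional, $H^i_{c,G'\times\sg}(\HH_C,\ov{\sv'_\kappa}(\theta_\kappa))$ is negligible for all $i$.
\end{proposition}

\begin{proof}
By \eqref{ss2}, it suffices to prove that $H^b_{G'_I\times\sg}(\PP(W_I)_C,\ov{\sv'_\kappa}(\theta_\kappa))$ is negligible for all $I$ and $b$. Fix $I$ and write $W=W_I$. Regard $\PP(W)$ as a linear subscheme of $\PP$, and put $\se_j=\Omega^j_{\PP(W)}\otimes\sv'_\kappa$.

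{\em Step 1: reduction to finite complexes.}
Every $P_I$-equivariant vector bundle $\se$ on $\PP(W)$ embeds in $\se(N)\otimes H^0(\so(N))^\vee$, with locally free cokernel. For large $N$ the target has no higher cohomology. Iterating, we get a finite equivariant resolution of $\se_j$ by vector bundles without higher cohomology. Let $E_j$ be its complex of global sections. It is a bounded complex of algebraic representations of $P_I$ on finite free $O$-modules. For every $O$-module $M$, the complex $E_j\otimes M$ computes $\rg(\PP(W),\se_j\otimes M)$.

By (HT2) and the equivariant Leray spectral sequence of $\operatorname{sp}$, it is now enough to show that the groups
\begin{equation}\label{pieces}
H^b\big(G'_I\times\sg,\;E_j\otimes_O(C/O_C)(\theta_\kappa\chi^{-j})\big)
\end{equation}
are negligible for $0\leq j\leq d$.

{\em Step 2: Galois cohomology.}
Let $w=|\kappa|/n-a$ be the Sen weight of $\theta_\kappa$. If $j\neq w$, the group \eqref{pieces} is negligible by Lemma \ref{tate}(1). So assume $j=w$. Then $n$ divides $|\kappa|$.

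Adding $(1;1,\ldots,1)$ to $\kappa$ does not change $\sv'_\kappa$ as a $G'$-bundle. It multiplies $\theta_\kappa$ by $\chi_F\chi^{-1}$, and $O_C(\chi_F\chi^{-1})$ is isogenous to $O_C$ by the Hodge--Tate sequence in height one. So we may assume that $|\kappa|=0$. Then $a=-w$, $\theta_\kappa=\chi^w$ and $\kappa\neq\kappa_w$.

By Lemma \ref{tate}(2), we must show that $H^b(G'_I,E_w\otimes F/O)$ is negligible for all $b$. The modules $H^b(G'_I,E_w)$ are finitely generated, since $G'_I$ is a compact $p$-adic Lie group. It therefore suffices to show that $H^*(G'_I,E)=0$, where $E=E_w[1/p]$.

{\em Step 3: Lie algebra cohomology.}
Let $\mathfrak p=\mathfrak l\oplus\mathfrak n$ be the Levi decomposition of $\Lie P_I$. By Lemma \ref{bott}, $H^*(\mathfrak n,E)$ contains no trivial representation of the Levi subgroup. Hence $H^*(\mathfrak p,E)=0$. The scalars act trivially on $E$, so $H^*(\mathfrak p\cap\mathfrak{sl}_n,E)=0$ as well.

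The Lie algebra $(\Lie G'_I)\otimes_{\Q_p}\ov F$ is a product of $f$ copies of $(\mathfrak p\cap\mathfrak{sl}_n)\otimes_F\ov F$. It acts on each summand $E\otimes_{F,\sigma}\ov F$ of $E\otimes_{\Q_p}\ov F$ through a single factor. By the K\"unneth formula, $H^*(\Lie G'_I,E)=0$. Now \eqref{lazard} gives $H^*(G'_I,E)=0$.
\end{proof}

\section{Cohomology of generalized Steinberg representations}\label{combinatorics}

Fix $0\leq j\leq d$. Set $v_m=e_m-e_{m-1}$. Set $v'_m=v_m$ for $m>n-j$, and $v'_{n-j}=e_{n-j}$.

\begin{proposition}\label{poincare}
The groups $H^i(G',\Sp_j\otimes\Q_p/\Z_p)$ have finite corank $c_i$, and
$$s^j(1+s)^f\sum_ic_is^i=\sum_{\substack{n_0+\cdots+n_r=n\\n_0\geq n-j}}s^r\,v'_{n_0}v_{n_1}\cdots v_{n_r}.$$
\end{proposition}

\begin{proof}
{\em Step 1: reduction to Levi subalgebras.}
Below, $I$ runs through the subsets of $\{n-j,\ldots,d\}$. The complex $\mathscr S_j^\bullet$ is a resolution of $\Sp_j[-j]$. By Shapiro's lemma, $\rg(G',\Sp_j\otimes\Q_p/\Z_p)[-j]$ is thus the total complex of the cubical diagram
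$$I\mapsto C^\bullet_{\rm cont}(G'_I,\Z_p)\otimes\Q_p/\Z_p .$$
The groups $H^*(G'_I,\Z_p)$ are finitely generated in each degree. So $c_i$ is finite, and it is the dimension of the cohomology in degree $i+j$ of the total complex of $I\mapsto C^\bullet_{\rm cont}(G'_I,\Q_p)$.

The group $G'_I$ acts trivially on $H^*(\Lie G'_I,\Q_p)$, because it acts through a connected algebraic group. By \eqref{lazard}, we may replace group cochains by Lie algebra cochains. Extend scalars to $\mathbf k=\ov\Q_p$ and adjoin the centre of $\mathfrak{gl}_n^{\oplus f}$. This multiplies the Poincar\'e polynomial by $(1+s)^f$, and the diagram becomes $I\mapsto C^\bullet(\mathfrak p_I^{\oplus f},\mathbf k)$.

Let $\mathfrak l_I$ be the standard Levi subalgebra of $\mathfrak p_I$. Restriction to $\mathfrak l_I^{\oplus f}$ is a quasi-isomorphism. So is the inclusion in $C^\bullet(\mathfrak l_I^{\oplus f},\mathbf k)$ of the invariant cochains, on which the differential is zero. Both maps are compatible with the transition maps. Therefore $s^j(1+s)^f\sum c_is^i$ is the Poincar\'e polynomial, for the total degree, of the homology of the dual complex
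\begin{equation}\label{bar}
\cdots\to\bigoplus_{|I|=r}H_*(\mathfrak l_I^{\oplus f})\to\bigoplus_{|I|=r-1}H_*(\mathfrak l_I^{\oplus f})\to\cdots\to H_*(\mathfrak{gl}_n^{\oplus f}).
\end{equation}

{\em Step 2: a bar complex.}
Let $\Lambda_m=H_*(\mathfrak{gl}_m^{\oplus f},\mathbf k)$. This is the homology of the compact group $\mathrm U(m)^f$. For the Pontryagin product, it is an exterior algebra with $f$ generators in each degree $1,3,\ldots,2m-1$. Its Poincar\'e polynomial is $e_m$, and stabilization gives inclusions $\Lambda_{m-1}\subset\Lambda_m$. Block sum is homotopic to the product of the two stabilization maps. So it induces the multiplication of the graded ring
$$R=\bigoplus_{m\geq0}\Lambda_mt^m\subset\Lambda_\infty[t].$$
Let $J=\bigoplus_{m\geq n-j}\Lambda_mt^m$, an ideal of $R$.

The subsets $I$ with $r$ elements correspond to the sequences of block sizes $(n_0,\ldots,n_r)$ with $n_0\geq n-j$. We have $H_*(\mathfrak l_I^{\oplus f})=\Lambda_{n_0}\otimes\cdots\otimes\Lambda_{n_r}$, and removing an element of $I$ multiplies two adjacent factors. Thus \eqref{bar} is the part of $t$-degree $n$ of the normalized bar complex that computes $\Tor^R(J,\mathbf k)$.

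{\em Step 3: reduction modulo $t$.}
The element $t$ is central, and it is a nonzerodivisor on both $R$ and $J$. Hence $\Tor^R(J,\mathbf k)=\Tor^{R/t}(J/t,\mathbf k)$. Put $N_m=(\Lambda_m/\Lambda_{m-1})t^m$ and $N=\bigoplus_{m\geq1}N_m$. Then
$$R/t=\mathbf k\oplus N,\qquad J/t=\Lambda_{n-j}t^{n-j}\oplus\bigoplus_{m>n-j}N_m .$$
For $m,m'\geq1$ we have $\Lambda_m\Lambda_{m'}\subset\Lambda_{\max(m,m')}\subset\Lambda_{m+m'-1}$. It follows that $N^2=0$ and that $N$ kills $J/t$. The normalized bar complex over $R/t$ therefore has zero differential, and
$$\Tor_r^R(J,\mathbf k)=(J/t)\otimes N^{\otimes r}.$$
Since $N_m$ has Poincar\'e polynomial $v_m$, the part of $t$-degree $n$ gives the stated formula.
\end{proof}

\section{Coherent cohomology of Lubin--Tate spaces}

\subsection{Proof of Theorem \ref{local}}

Suppose that $\kappa$ is not exceptional. By Propositions \ref{transfer} and \ref{vanishing}, the groups $H^i_{c,G\times\sg}(X_C,\ov{\sv_\kappa})$ are negligible. Claim (1) follows from \eqref{LTfinal} with $w=0$.

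For claim (2), apply Proposition \ref{transfer} with $\kappa=0$ and $k=w$. Evaluate the two sides by \eqref{LTfinal} and Proposition \ref{constant}. With $M=H^n_\gm(\Omega^w)$ and $M'=\Sp_{d-w}\otimes\Q_p/\Z_p$, we get
$$\big(H^i(G,M)\oplus H^{i-1}(G,M)\big)\otimes_{\bO}O_L\sim\big(H^i(G',M')\oplus H^{i-1}(G',M')\big)\otimes_{\Z_p}O_L.$$
The right side has finite corank by Proposition \ref{poincare}, hence so does $H^i(G,M)$. The equality of coranks follows by induction on $i$. \qed

\subsection{Proof of Theorem \ref{main}}

Let $\delta=f(n^2-1)$ be the dimension of $G$ over $\Q_p$. For a torsion $\bO$-module $M$, put $M^*=\Hom_{\bO}(M,\bF/\bO)$.

\begin{lemma}\label{duality}
For every automorphic bundle $\sv$ we have
$$H^i(G,\sv)\sim H^{\delta-i}\big(G,H^n_\gm(\sv^\vee\otimes\Omega^d)\big)^* .$$
\end{lemma}

\begin{proof}
Let $M=H^n_\gm(\sv^\vee\otimes\Omega^d)$. The Grothendieck residue $H^n_\gm(\Omega^d)\to\bF/\bO$ does not depend on the coordinates, so it is $G$-invariant. By local duality it identifies $\sv/\gm^k\sv$ with $M[\gm^k]^*$. Passing to the limit, we obtain $H^i(U,\sv)=H_i(U,M)^*$ for every open subgroup $U\subset G$.

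Take $U$ normal and uniform. It is a Poincar\'e duality group of dimension $\delta$ \cite[V.2.5.8]{Laz}. The group $G$ acts on its orientation module by the determinant of the adjoint representation, which is $1$. So $H_i(U,M)\simeq H^{\delta-i}(U,M)$, compatibly with the action of $G/U$. Up to isogeny, the cohomology of $G$ is the module of $G/U$-invariants in that of $U$, and invariants under this finite group commute with duality.
\end{proof}

The bundle $\sv_\kappa^\vee\otimes\Omega^d$ is isogenous to $\sv_{\kappa^*}$, where
$$\kappa^*=(-a-d;\,1-\lambda_d,\ldots,1-\lambda_1).$$
The map $\kappa\mapsto\kappa^*$ is an involution that respects congruence of weights, and $\kappa_j^*=\kappa_{d-j}$. So $\kappa$ is exceptional if and only if $\kappa^*$ is.

By Lemma \ref{duality} and Theorem \ref{local}, $H^i(G,\sv_\kappa)$ is isogenous to a finite free $\bO$-module. Its torsion submodule is therefore negligible, and the quotient is finite free. The rank is $0$ if $\kappa$ is not exceptional, which proves (1).

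For $\Omega^j$ the rank is $c_{\delta-i}$, in the notation of Proposition \ref{poincare}. Replace $s$ by $s^{-1}$ in that proposition, and use the identities
$$s^{fm^2}e_m(s^{-1})=e_m(s),\qquad s^{fm^2}v_m(s^{-1})=b_m(s).$$
This gives the formula in (2). \qed

\begin{remark}\label{total}
Let $f=1$. Then $e_m(1)=2^m$ and $v_m(1)=2^{m-1}$. By Proposition \ref{poincare}, $2Q_j(1)$ is the coefficient of $z^j$ in
$$2^{n-j}\Big(1+\frac z{1-2z}\Big)\Big(1-\frac z{1-2z}\Big)^{-1}=2^{n-j}\,\frac{1-z}{1-3z}.$$
Hence $Q_j(1)=2^{n-j}3^{j-1}$ for $j\geq1$.
\end{remark}

\subsection{Proof of Theorem \ref{cyclo}}

Let $F=\Q_p$. We have $\pi_{2t}E_n=\sll^{-t}$, and the odd homotopy groups of $E_n$ vanish. The weight $(-t;0)$ is exceptional only for $t=0$ and $t=n$, where it is congruent to $\kappa_0$ and $\kappa_d$ respectively.

Choose $\varphi\in S\mathbb G_n$ lifting the Frobenius in $\widehat\Z$. Then $\rg(S\mathbb G_n,\pi_{2t}E_n)$ is the fibre of $\varphi-1$ on $\rg(G,\pi_{2t}E_n)$. By Theorem \ref{main}, $H^i(G,\pi_{2t}E_n)[1/p]$ is finite-dimensional over $\breve\Q_p$. The semilinear operator $\varphi$ acts bijectively on a lattice in it, namely the image of $H^i(G,\pi_{2t}E_n)$. So this space is an isocrystal of slope $0$ over $\ov{\mathbf F}_p$. Hence $\varphi-1$ is surjective on it, and its kernel is a $\Q_p$-form.

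It follows that $H^*(S\mathbb G_n,\pi_{2t}E_n)\otimes\Q$ has Poincar\'e polynomial $Q_0$ for $t=0$ and $Q_d$ for $t=n$, and that it vanishes for all other $t$.

The Devinatz--Hopkins spectral sequence
$$H^i(S\mathbb G_n,\pi_{2t}E_n)\Rightarrow\pi_{2t-i}E_n^{hS\mathbb G_n}$$
converges strongly and has a horizontal vanishing line on a finite page (see \cite{DH} and \cite[\S2.3]{Li}). So it still converges after tensoring with $\Q$. It then degenerates, by the argument of \cite[Lemma 2.9]{Li}: the central element $1+p\in\mathbb G_n$ acts on the spectral sequence, and it acts by different scalars on the rows $t=0$ and $t=n$. This gives the Poincar\'e polynomial in Theorem \ref{cyclo}. The total dimension follows from Remark \ref{total}. \qed

\begin{thebibliography}{BSSW}
\bibitem[BSSW]{BSSW} T.~Barthel, T.~Schlank, N.~Stapleton, J.~Weinstein, {\em On the rationalization of the $K(n)$-local sphere}, arXiv:2402.00960.
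\bibitem[Beh]{Beh} M.~Behrens, {\em The homotopy groups of $S_{E(2)}$ at $p\geq5$ revisited}, Adv. Math. 230 (2012), 458--492.
\bibitem[BMS]{BMS} B.~Bhatt, M.~Morrow, P.~Scholze, {\em Integral $p$-adic Hodge theory}, Publ. Math. IH\'ES 128 (2018), 219--397.
\bibitem[CDHN]{CDHN} P.~Colmez, G.~Dospinescu, J.~Hauseux, W.~Nizio\l, {\em $p$-adic \'etale cohomology of period domains}, Math. Ann. 381 (2021), 105--180.
\bibitem[DH]{DH} E.~Devinatz, M.~Hopkins, {\em Homotopy fixed point spectra for closed subgroups of the Morava stabilizer groups}, Topology 43 (2004), 1--47.
\bibitem[Fal]{Fal} G.~Faltings, {\em A relation between two moduli spaces studied by V.~G.~Drinfeld}, Contemp. Math. 300 (2002), 115--129.
\bibitem[FGL]{FGL} L.~Fargues, A.~Genestier, V.~Lafforgue, {\em L'isomorphisme entre les tours de Lubin--Tate et de Drinfeld}, Progr. Math. 262, Birkh\"auser, 2008.
\bibitem[HG]{HG} M.~Hopkins, B.~Gross, {\em Equivariant vector bundles on the Lubin--Tate moduli space}, Contemp. Math. 158 (1994), 23--88.
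\bibitem[Hub]{Hub} R.~Huber, {\em \'Etale cohomology of rigid analytic varieties and adic spaces}, Aspects Math. E30, Vieweg, 1996.
\bibitem[Laz]{Laz} M.~Lazard, {\em Groupes analytiques $p$-adiques}, Publ. Math. IH\'ES 26 (1965).
\bibitem[Li]{Li} J.~Li, {\em Toward the rationalized cyclotomic extension of $K(n)$-local spheres}, arXiv:2612.47537.
\bibitem[Orl]{Orl} S.~Orlik, {\em Equivariant vector bundles on Drinfeld's upper half space}, Invent. Math. 172 (2008), 585--656.
\bibitem[PY]{PY} G.~Pignon-Ywanne, {\em Mod $p$ Poincar\'e duality for $p$-adic period domains}, arXiv:2512.25029.
\bibitem[SS]{SS} P.~Schneider, U.~Stuhler, {\em The cohomology of $p$-adic symmetric spaces}, Invent. Math. 105 (1991), 47--122.
\bibitem[Sch1]{Sch1} P.~Scholze, {\em $p$-adic Hodge theory for rigid-analytic varieties}, Forum Math. Pi 1 (2013), e1.
\bibitem[Sch2]{Sch2} P.~Scholze, {\em \'Etale cohomology of diamonds}, arXiv:1709.07343.
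\bibitem[SW]{SW} P.~Scholze, J.~Weinstein, {\em Moduli of $p$-divisible groups}, Camb. J. Math. 1 (2013), 145--237.
\bibitem[Sen]{Sen} S.~Sen, {\em Continuous cohomology and $p$-adic Galois representations}, Invent. Math. 62 (1980), 89--116.
\bibitem[Str]{Str} N.~Strickland, {\em Gross--Hopkins duality}, Topology 39 (2000), 1021--1033.
\bibitem[Tam]{Tam} G.~Tamme, {\em On an analytic version of Lazard's isomorphism}, Algebra Number Theory 9 (2015), 937--956.
\bibitem[Tat]{Tat} J.~Tate, {\em $p$-divisible groups}, Proc. Conf. Local Fields (Driebergen, 1966), Springer, 1967, 158--183.
\bibitem[Wei]{Wei} J.~Weinstein, {\em Semistable models for modular curves of arbitrary level}, Invent. Math. 205 (2016), 459--526.
\bibitem[Wes]{Wes} C.~Westerland, {\em A higher chromatic analogue of the image of $J$}, Geom. Topol. 21 (2017), 1033--1093.
\end{thebibliography}
\end{document}
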